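# Every holomorphic vector field with nilpotent linear part has a convergent $\mathfrak{sl}_2$ normal form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stolovitch and Verstringe proved that a holomorphic vector field with regular nilpotent linear part $N$ is holomorphically normalizable if its formal normal form is $N+fN^*$, where $f$ is a first integral of both $N$ and $N^*$. We prove that holomorphic normalization is always possible: in every dimension, for every nilpotent $N$, and with no condition on the normal form. The normalizing transformation has to be chosen suitably, since we show that the standard choice can diverge. We also prove that the standard choice converges whenever its normal form is $N+fN^*$, without assuming that $N$ is regular or that $Nf=0$.

## 1. Introduction

We regard vector fields both as derivations and as maps, so that $[X,Y]=DY\cdot X-DX\cdot Y$. Let $N$ be a nilpotent linear vector field on $\mathbb C^n$. Fix linear vector fields $M,H$ with
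$$[H,M]=2M,\qquad [H,N]=-2N,\qquad [M,N]=H .$$
In suitable linear coordinates, $M$ is the adjoint $N^*$. A vector field $N+W$ with $W=O(|x|^2)$ is in **normal form** if $[M,W]=0$. This is the $\mathfrak{sl}_2$ normal form of Cushman and Sanders [CS]. When $M=N^*$ it is also Belitskii's normal form [Be], and it is the one studied in [SV].

Let $V=N+R$ with $R=O(|x|^2)$. A transformation $\Phi=\mathrm{id}+U$, with $U=O(|x|^2)$, is **normalizing** if $\Phi^*V:=(D\Phi)^{-1}V\circ\Phi$ is a normal form $N+W$. The conjugacy equation is
$$[N,U]+W=R\circ(\mathrm{id}+U)-DU\cdot W. \tag{1}$$
The homogeneous vector fields of each degree split as
$$\operatorname{Im}\mathrm{ad}_N\oplus\operatorname{Ker}\mathrm{ad}_M\qquad\text{and as}\qquad \operatorname{Ker}\mathrm{ad}_N\oplus\operatorname{Im}\mathrm{ad}_M .$$
So (1) has exactly one formal solution for each choice of the component $U^0$ of $U$ in $\operatorname{Ker}\mathrm{ad}_N$. We call the solution with $U^0=0$ **distinguished**. Conventions for singling out one solution vary in the literature; this is the convention of [BV].

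### Previous results

* For $n=2$, Stróżyna and Żołądek [SZ1] proved that the Takens normal form can always be reached holomorphically. Loray [Lo] gave a geometric proof.
* For $n=3$, Stróżyna and Żołądek [SZ2] found a divergent reduction to their multidimensional Takens form. That form uses a different complement to $\operatorname{Im}\mathrm{ad}_N$.
* For general $N$, the best unconditional result I know is due to Bonckaert and Verstringe [BV], building on [IL] and [LS]. The distinguished transformation is Gevrey-1, and a suitable truncation leaves an exponentially small remainder. They obtain convergence when $V$ is formally linearizable, and they expect the distinguished normal form to diverge in general.
* The best convergence result I know for $n\ge3$ is that of Stolovitch and Verstringe [SV]. Assume that $N$ is *regular*, meaning that it has no Jordan block of size one. If the normal form is $N+fM$ with $Nf=Mf=0$, then the associated transformation converges.

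### New results

**Theorem A.** *Every germ $V$ of holomorphic vector field vanishing at $0\in\mathbb C^n$, with nilpotent linear part, has a convergent normalizing transformation. More precisely, for every formal normalizing transformation $\hat\Phi$ and every $k\geq 1$, there is a convergent one with the same $k$-jet. It can be chosen real if $V$, $M$ and $\hat\Phi$ are real.*

For example, every analytic germ with linear part $y\partial_x+z\partial_y$ is analytically conjugate to
$$\dot x=y+xP_1,\qquad \dot y=z+yP_1+xP_2,\qquad \dot z=zP_1+yP_2+P_3,$$
where the $P_i$ are convergent series in $x$ and $xz-y^2/2$. The formal shape is given in [IL]. Convergence of the $P_i$ follows from Theorem A on setting $z=0$.

**Corollary.** *Let $V_\varepsilon$, $\varepsilon\in(\mathbb C^m,0)$, be any holomorphic unfolding of $V$. There is a holomorphic family of local biholomorphisms $\Phi_\varepsilon$ such that $\Phi_\varepsilon^*V_\varepsilon-N$ commutes with $M$.*

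The next two theorems concern the distinguished transformation. The first removes regularity and the condition $Nf=0$ from the criterion of [SV]. The remaining condition $Mf=0$ only says that $N+fM$ is a normal form.

**Theorem B.** *Let $V$ be holomorphic with nilpotent linear part $N\neq0$. Let $\Phi=\mathrm{id}+U$ be a formal normalizing transformation with $\Phi^*V=N+fM$ for some formal series $f$. If $U^0$ converges, in particular if $\Phi$ is distinguished, then $\Phi$ and $f$ converge.*

The second confirms the expectation of [BV]. It shows that the freedom of choice in Theorem A is needed.

**Theorem C.** *There is a polynomial vector field on $\mathbb C^4$ with nilpotent linear part whose distinguished transformation and distinguished normal form both diverge. There is such a field on $\mathbb C^6$ with regular linear part.*

### Method

We grade vector fields by their $\mathrm{ad}_H$-weight and prove Theorem A in two steps.

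First we remove all nonlinear terms of weight $\le-2$ (§§3–5). An $L^2$ estimate and Newton's method remove the terms in a cone of negative weights. A rescaling that fixes $N$ then shrinks the remaining terms enough to allow a wider cone, and we iterate. The estimate follows Hörmander's method [Hö]. Its use was suggested by the extension of CR structures to the pseudoconcave side [Ki]. The rescaling is a modification of the contracting action on a Slodowy slice (see [GG]).

Second, we obtain the rest of the transformation from a Birkhoff factorization of the flow of $V$ (§6). This step was suggested by Loray's gluing argument [Lo] and by the relation between nilpotent slices and loop groups [MV].

## 2. Preliminaries

### Weights

The space $E$ of linear forms is a direct sum of irreducible $\mathfrak{sl}_2$-modules. Each has a basis $e_0,\dots,e_\lambda$ with
$$\begin{gathered}He_m=(\lambda-2m)e_m,\qquad Ne_m=\sqrt{(m+1)(\lambda-m)}\,e_{m+1},\\ Me_m=\sqrt{m(\lambda-m+1)}\,e_{m-1}.\end{gathered} \tag{2}$$
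We take these basis vectors as coordinates $x_1,\dots,x_n$. Then $Hx_i=h_ix_i$ with $h_i\in\mathbb Z$, and the constant matrices $DN$ and $DM$ are adjoint.

The monomial field $x^\alpha\partial_i$ has **order** $p=|\alpha|-1$ and **weight** $\mu=\alpha\cdot h-h_i$. The weight is its eigenvalue under $\mathrm{ad}_H$. Thus $N$ has $(p,\mu)=(0,-2)$, and a field commuting with $M$ has only weights $\ge0$.

Order and weight are additive. In particular, for each term of $X\circ(\mathrm{id}+U)$ or $(\mathrm{id}+U)^*X$, the pair $(p,\mu)$ is the sum of the pairs of one term of $X$ and finitely many terms of $U$.

Let $\mathfrak g_k$ be the space of formal vector fields all of whose terms have order $\ge k$.

### A Hilbert norm

As in [LS], declare the monomials orthogonal, with $\|x^\alpha\|^2=\alpha!/|\alpha|!$. For vector fields put $\|X\|^2=\sum_i\|X^i\|^2$.

This is the norm obtained by identifying homogeneous polynomials of degree $d$ with symmetric tensors in $E^{\otimes d}$. Multiplication is the tensor product followed by the orthogonal projection $\mathrm{Sym}$. Hence $\|fg\|\le\|f\|\|g\|$ for homogeneous $f,g$.

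A homogeneous field $X$ of order $p\geq 0$ defines a map $A_X:E\to E^{\otimes(p+1)}$, $x_i\mapsto X^i$, of operator norm at most $\|X\|$. For homogeneous $f,g$ of degrees $d\geq1$ and $d+p$,
$$Xf=d\,\mathrm{Sym}(A_X\otimes1)f,\qquad X^*g=d\,\mathrm{Sym}(A_X^*\otimes1)g. \tag{3}$$
In particular $\|Xf\|\le d\|X\|\|f\|$. Also $N^*=M$ on polynomials, and hence $\mathrm{ad}_N^*=\mathrm{ad}_M$ on vector fields.

### Banach algebra norms

Put
$$|f|_r=\sum_\alpha|f_\alpha|\,\|x^\alpha\|\,r^{|\alpha|},\qquad |X|_r=\sum_i|X^i|_r,\qquad |X|'_r=\frac{d}{dr}|X|_r .$$
Since $n^{-|\alpha|/2}\le\|x^\alpha\|\le1$, a series converges exactly when one of its norms $|\cdot|_r$, $r>0$, is finite. Projections onto sets of monomials do not increase these norms. Checking on monomials gives
$$|fg|_r\le|f|_r|g|_r,\qquad |\partial_if|_r\le|f|'_r\le\delta^{-1}|f|_{r+\delta}. \tag{4}$$

If $f$ is a monomial of degree $d$, the $i$-th term in the Taylor expansion of $f\circ(\mathrm{id}+U)$ has norm at most $|f|_1\binom di r^{d-i}|U|_r^i$. So for any $f$, if $|U|_r\le\delta$, then
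$$\Big|f\circ(\mathrm{id}+U)-\sum_{i<j}\tfrac1{i!}D^if\cdot U^i\Big|_r\le\Big(\frac{|U|_r}{\delta}\Big)^j|f|_{r+\delta}\qquad(j=0,1,2). \tag{5}$$

**Lemma 1.** *Let $U\in\mathfrak g_1$ and $\eta=|U|_{r+\delta}/\delta\le\frac12$. Put $\Delta=(\mathrm{id}+U)^*V-V$. Then*
$$|\Delta|_r\le4\eta|V|_{r+\delta},\qquad |\Delta+[V,U]|_r\le5\eta^2|V|_{r+\delta}.$$

*Proof.* By (4), multiplication by $DU$ has norm at most $\eta$ for $|\cdot|_r$. Apply (5) to the identities
$$(I+DU)\Delta=V\circ(\mathrm{id}+U)-V-DU\cdot V,$$
$$\Delta+[V,U]=\big(V\circ(\mathrm{id}+U)-V-DV\cdot U\big)-DU\cdot\Delta .\qquad\square$$

**Lemma 2.** *Let $1\ge r_0>r_1>\cdots$ tend to $r_\infty>0$. Let $U_m\in\mathfrak g_k$ satisfy $|U_m|_{r_{m+1}}\le(r_m-r_{m+1})^2$. Then $(\mathrm{id}+U_0)\circ\cdots\circ(\mathrm{id}+U_m)$ converges for $|\cdot|_{r_\infty}$ to a map $\mathrm{id}+u$, with $u\in\mathfrak g_k$ and $|u|_{r_\infty}\le\sum_m|U_m|_{r_{m+1}}$.*

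*Proof.* Write the composition as $\mathrm{id}+u_m$, so that $u_m=U_m+u_{m-1}\circ(\mathrm{id}+U_m)$. By (5) with $j=0$ and induction,
$$|u_m|_{r_{m+1}}\le\sum_{i\le m}|U_i|_{r_{i+1}}\le1.$$
By (5) with $j=1$, $|u_m-u_{m-1}|_{r_{m+1}}\le2(r_m-r_{m+1})$, which is summable. $\square$

**Lemma 3 (factorization).** *Let $\Pi$ be the projection onto a set of monomial fields, and let $g\in\mathfrak g_k$, $k\geq1$. There are unique $u,v\in\mathfrak g_k$ with*
$$(\mathrm{id}+g)\circ(\mathrm{id}+u)=\mathrm{id}+v,\qquad \Pi u=u,\qquad\Pi v=0 .$$
*If $|g|_{r+2\delta}\le\delta/2$, then $|u|_r,|v|_r\le|g|_{r+2\delta}$.*

*The same holds when the coefficients are Laurent series in a parameter $z$, equipped with the $\ell^1$ norm, and $\Pi$ projects onto a set of monomials $z^jx^\alpha\partial_i$.*

*Proof.* The conditions are equivalent to
$$u=-\Pi\big(g\circ(\mathrm{id}+u)\big),\qquad v=(1-\Pi)\big(g\circ(\mathrm{id}+u)\big).$$
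The first equation determines $u$ order by order. By (4) and (5), its right side maps the ball $|u|_r\le\delta$ of $\mathfrak g_k$ to itself, with Lipschitz constant at most $\delta^{-1}|g|_{r+2\delta}\le\frac12$. So the solution lies in this ball, and (5) gives the bounds. Estimates (4) and (5) remain valid for coefficients in the Banach algebra $\ell^1(\mathbb Z)$. $\square$

## 3. An $L^2$ estimate

The first lemma says that the commutator of a vector field with the adjoint of another is an operator of first order.

**Lemma 4.** *Let $X,Y$ be homogeneous fields of orders $p,q\ge0$. Let $f,g$ be homogeneous polynomials of degrees $d,d'$, with $d+p=d'+q$. Then*
$$|\langle Xf,Yg\rangle-\langle Y^*f,X^*g\rangle|\le5(p+1)(q+1)\sqrt{dd'}\,\|X\|\|Y\|\|f\|\|g\|.$$

*Proof.* Normalize the four norms to $1$. Put
$$m=(p+1)(q+1),\qquad T=d+p,\qquad e=d-q=d'-p.$$
If $dd'=0$, both inner products vanish. Otherwise, if $e\le1$, they are bounded by $dd'\le m$ and by $1$ respectively. So assume $e\ge2$. By (3),
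$$\langle Xf,Yg\rangle=\frac{dd'}{T!}\sum_{\pi\in S_T}\langle\pi(A_X\otimes1)f,(A_Y\otimes1)g\rangle,$$
$$\langle Y^*f,X^*g\rangle=\frac{e^2}{e!}\sum_{\pi\in S_e}\langle\pi(A_Y^*\otimes1)f,(A_X^*\otimes1)g\rangle,$$
where $\pi$ permutes the tensor slots. Every summand has modulus at most $1$. Put
$$c_0=\langle(A_X\otimes A_Y^*\otimes1^{\otimes(e-2)})f,g\rangle .$$

The tensors $f,g$ and the values of $A_X,A_Y$ are symmetric. Hence a summand of the first sum equals $c_0$ whenever $\pi\{1,\dots,p+1\}$ is disjoint from $\{1,\dots,q+1\}$. The proportion of other permutations is at most $m/T$. Likewise, a summand of the second sum equals $c_0$ whenever $\pi(1)\ne1$. The proportion of other permutations is $1/e$.

The difference to be estimated is therefore at most
$$\frac{2m\,dd'}{T}+2e+(dd'-e^2).$$
Finally, $dd'-e^2=e(p+q)+pq\le me$, and both $dd'/T$ and $e$ are at most $\min(d,d')$. $\square$

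For a polynomial vector field $F$, put $\mathcal D_XF=(XF^1,\dots,XF^n)$. Put also $\|F\|_*^2=\sum_p(p+1)\|F_p\|^2$, where $F_p$ is the part of order $p$. Let $X,Y$ vanish at $0$, and note that $\sum_p(p+1)\|X_p\|\le|X|'_1$. Summing Lemma 4 over components and degrees, with the Cauchy–Schwarz inequality, gives
$$|\langle\mathcal D_XF,\mathcal D_YF\rangle-\langle\mathcal D_Y^*F,\mathcal D_X^*F\rangle|\le5\,|X|'_1|Y|'_1\,\|F\|_*^2 . \tag{6}$$
Here $\mathcal D_X^*F$ is a polynomial, and $\mathcal D_XF$ has finite Hilbert norm if $|X|'_1<\infty$.

From now on fix $k\ge1$. For $0<s\le\frac12$, let $P_s$ be the projection onto the monomial fields with
$$p\ge k\qquad\text{and}\qquad\mu+2+sp<\tfrac12 .$$
Put $c=(10|N|_1+k+5)^{-1}$.

**Proposition 5.** *Let $0<r\le1$, and let $R\in\mathfrak g_1$ satisfy $|R|'_r\le cs$. For every $B=P_sB$ with $|B|_r<\infty$, there is $U\in\mathfrak g_k$ such that*
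$$P_s[N+R,U]=B,\qquad |U|_{r-\delta}\le2\sqrt n\,\delta^{-n/2}|B|_r\quad(0<\delta<r).$$

*Proof.* The substitution $X\mapsto r^{-1}X(r\,\cdot)$ reduces the statement to $r=1$. Put $\epsilon=|R|'_1$. Write $\mathrm{ad}_{N+R}=L-J$, where
$$L=\mathrm{ad}_N+\mathcal D_R,\qquad JF=DR\cdot F .$$
By (3), $J$ has Hilbert operator norm at most $\epsilon$.

Let $F=P_sF$ be a polynomial field. Its terms satisfy $-\mu\ge1+s(p+1)$, so
$$\|\mathrm{ad}_MF\|^2-\|\mathrm{ad}_NF\|^2=-\langle\mathrm{ad}_HF,F\rangle\ge\|F\|^2+s\|F\|_*^2 .$$
We have $\mathrm{ad}_N=\mathcal D_N-DN$, and constant matrices commute with $\mathcal D_R$. So the matrix $DN$ cancels from the cross terms of $\|L^*F\|^2-\|LF\|^2$. These cross terms equal
$$2\operatorname{Re}\big(\langle\mathcal D_N^*F,\mathcal D_R^*F\rangle-\langle\mathcal D_RF,\mathcal D_NF\rangle\big).$$
Applying (6) to the pairs $(R,N)$ and $(R,R)$, we get
$$\|L^*F\|^2\ge\|F\|^2+\big(s-10|N|_1\epsilon-5\epsilon^2\big)\|F\|_*^2\ge\|F\|^2 .$$

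Let $Q$ be the projection onto $\mathfrak g_k$. On fields of degree $\le k$, the operator $\mathcal D_R$ has norm at most $k\epsilon$. Hence $(1-Q)L^*F=(1-Q)\mathcal D_R^*F$ has norm at most $k\epsilon\|F\|$. Putting $SF=Q(L^*-J^*)F$, we obtain
$$\|SF\|\ge\big(1-(k+1)\epsilon\big)\|F\|\ge\tfrac12\|F\|.$$

The functional $SF\mapsto\langle F,B\rangle$ is thus well defined and has norm at most $2\|B\|$. By the Riesz theorem there is $U\in\mathfrak g_k$ with $\|U\|\le2\|B\|\le2|B|_1$ such that
$$\langle F,B\rangle=\langle SF,U\rangle=\langle F,[N+R,U]\rangle$$
for every polynomial $F=P_sF$. These pairings are finite sums, so $P_s[N+R,U]=B$.

Finally, $\sum_\alpha(1-\delta)^{2|\alpha|}\le\delta^{-n}$. So the Cauchy–Schwarz inequality gives $|U|_{1-\delta}\le\sqrt n\,\delta^{-n/2}\|U\|$. $\square$

## 4. Removing a cone of negative weights

Call $V=N+R$ **prepared** if $R\in\mathfrak g_1$ and all terms of $R$ of order $<k$ have weight $\ge0$. This property is preserved by transformations in $\mathrm{id}+\mathfrak g_k$, which do not change those terms. Put $\kappa=2n+4$.

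**Proposition 6.** *There is $s_*>0$, depending only on $N$ and $k$, with the following property. Let $0<s\le s_*$ and $\frac12\le r\le1$. Let $V=N+R$ be prepared, with $|R|_r\le s^\kappa$. Then there is $\psi\in\mathfrak g_k$ such that, with $R'=(\mathrm{id}+\psi)^*V-N$:*

1. *all terms of $\psi$ have weight $\le0$, and $|\psi|_{r-s}\le s^4$;*
2. *all terms of $R'$ satisfy $\mu+2+sp\ge\frac12$, and $|R'|_{r-s}\le1$.*

*Proof.* Each smallness requirement on $s$ below depends only on $N$ and $k$. Put $\nu=|N|_1+1$ and
$$\delta_m=2^{-m}s/24,\qquad r_0=r-s/4,\qquad r_{m+1}=r_m-3\delta_m .$$
Then $r_m\to r-s/2$.

*Newton iteration.* Starting from $V_0=V$, we construct prepared fields $V_m=N+R_m$ with
$$|P_sR_m|_{r_m}\le\delta_m^{2n+3},\qquad |R_m|'_{r_m}\le s^2+4\nu\sum_{i<m}\delta_i^2 . \tag{7}$$
For small $s$, (7) holds for $m=0$ by (4).

Assume (7) for $m$. For small $s$ it implies $|R_m|'_{r_m}\le cs$ and $|V_m|_{r_m}\le\nu$. Proposition 5 gives $U_m\in\mathfrak g_k$ with
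$$P_s[V_m,U_m]=P_sR_m,\qquad |U_m|_{r_m-\delta_m}\le\delta_m^{n+3}.$$
Put $V_{m+1}=(\mathrm{id}+U_m)^*V_m=V_m+\Delta_m$. Then $P_sR_{m+1}=P_s(\Delta_m+[V_m,U_m])$. Apply Lemma 1 at radius $r_m-2\delta_m$, with $\eta\le\delta_m^{n+2}$, and then (4). For small $s$ this yields
$$|P_sR_{m+1}|_{r_{m+1}}\le5\nu\delta_m^{2n+4}\le\delta_{m+1}^{2n+3},\qquad |\Delta_m|'_{r_{m+1}}\le4\nu\delta_m^{n+1}\le4\nu\delta_m^2 .$$
This proves (7) for $m+1$.

By Lemma 2, the compositions of the maps $\mathrm{id}+U_m$ converge to $\mathrm{id}+g$, with $g\in\mathfrak g_k$ and $|g|_{r-s/2}\le s^4$. Each Taylor coefficient of a pullback depends continuously on finitely many coefficients of the map. So $\tilde R=(\mathrm{id}+g)^*V-N$ satisfies $P_s\tilde R=0$. Since $N+\tilde R$ is prepared, all terms of $\tilde R$ satisfy $\mu+2+sp\ge\frac12$.

*Discarding the positive weights.* Apply Lemma 3 at radius $r-3s/4$, with $\delta=s/8$ and with $\Pi$ the projection onto weights $\ge1$. It gives
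$$(\mathrm{id}+g)\circ(\mathrm{id}+u)=\mathrm{id}+\psi,$$
where $u$ has weights $\ge1$, $\psi$ has weights $\le0$, and $|\psi|_{r-3s/4}\le s^4$.

Now $N+R'=(\mathrm{id}+u)^*(N+\tilde R)$. The quantity $\mu+2+sp$ is $0$ on $N$ and at least $\frac12$ on $\tilde R$, and each term of $u$ increases it by at least $1$. So it is at least $\frac12$ on $R'$. Lemma 1 with $\delta=s/4$ gives $|R'|_{r-s}\le s^\kappa+16\nu s^3\le1$. $\square$

## 5. Removing all weights $\le-2$

**Proposition 7.** *Let $V$ be holomorphic and prepared. There is a convergent $\Phi\in\mathrm{id}+\mathfrak g_k$ such that all terms of $\Phi^*V-N$ have weight $\ge-1$.*

*Proof.* Put $s_j=2^{-j}s_0$ and $t_j=s_{j+1}^{2\kappa}$. The sum $\sum_js_j\log(1/t_j)$ tends to $0$ with $s_0$. We can therefore fix $s_0\le\min(s_*,\frac1{16})$ such that
$$\prod_{j\ge0}t_j^{s_j}\ge\tfrac12 .$$
Put $r_0=1$ and $r_{j+1}=r_j-s_j$, so that $r_j\ge\frac12$. After conjugating $V$ by a homothety, which does not affect the statement, we may assume $|V-N|_1\le s_0^\kappa$.

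Let $\Lambda_j$ be the linear map $x_i\mapsto t_j^{h_i+s_j}x_i$. The operation $X\mapsto t_j^2\Lambda_j^*X$ multiplies a monomial field by $t_j^{\mu+2+s_jp}$. In particular it fixes $N$.

We define prepared fields $V_j$ with $|V_j-N|_{r_j}\le s_j^\kappa$, starting from $V_0=V$. Given $V_j$, let $\psi_j$ be given by Proposition 6 for $(s_j,r_j)$, and put
$$V_{j+1}=t_j^2\,\Lambda_j^*\big((\mathrm{id}+\psi_j)^*V_j\big).$$
By conclusion 2 of that proposition, $|V_{j+1}-N|_{r_{j+1}}\le t_j^{1/2}=s_{j+1}^\kappa$. So the construction continues indefinitely.

We now undo the rescalings. Put
$$\Gamma_j=\Lambda_0\cdots\Lambda_{j-1},\qquad\tau_j=\prod_{i<j}t_i\le1,\qquad\rho_j=\prod_{i<j}t_i^{s_i}\ge\tfrac12,$$
and define
$$\tilde\psi_j=\Gamma_j\circ\psi_j\circ\Gamma_j^{-1},\qquad\Phi_j=(\mathrm{id}+\tilde\psi_0)\circ\cdots\circ(\mathrm{id}+\tilde\psi_j).$$
By induction on $j$,
$$(\mathrm{id}+\psi_j)^*V_j=\tau_j^2\,\Gamma_j^*(\Phi_j^*V). \tag{8}$$

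Passing from $\psi_j$ to $\tilde\psi_j$ multiplies a monomial by $\tau_j^{-\mu}\rho_j^{-p}$. **Since $\psi_j$ has only weights $\mu\le0$, this factor is at most $2^p$.** Hence
$$|\tilde\psi_j|_{1/4}\le|\psi_j|_{1/2}\le s_j^4 .$$
Lemma 2, with the radii $\frac14-\sum_{i<j}s_i\ge\frac18$, shows that $\Phi_j$ tends to a convergent map $\Phi\in\mathrm{id}+\mathfrak g_k$.

Since $\Gamma_j$ is diagonal, (8) shows that all terms of $\Phi_j^*V-N$ satisfy $\mu+2+s_jp\ge\frac12$. A fixed monomial with $\mu\le-2$ violates this inequality for all large $j$. So its coefficient in $\Phi^*V-N$ is zero. $\square$

## 6. The remaining terms

**Proposition 8.** *Let $V=N+R$ be holomorphic, and suppose that all terms of $R\in\mathfrak g_1$ have weight $\ge-1$. Then the distinguished normalizing transformation of $V$ converges.*

*Proof.* Let $\Theta=\mathrm{id}+\theta$ be this transformation, and let $X=\Theta^*V=N+W$.

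All terms of $\theta$ have weight $\ge1$. Indeed, if this holds in orders $<p$, then the right side of (1) has weights $\ge-1$ in order $p$. Solving (1) inverts $\mathrm{ad}_N$ on its image, which raises weights by $2$.

For a vector field $Y$, write $\varphi_Y^z$ for its flow at time $z$. If $Y$ is a formal field with nilpotent linear part, the Taylor coefficients of $\varphi_Y^z$ are polynomials in $z$, because $Y$ acts nilpotently on each jet space. Below, products of maps denote composition in $x$ with $z$ fixed. Define the **level** of a term $z^jx^\alpha\partial_i$ to be $j+\mu$. Levels are additive, as weights are.

*Step 1: the flow of the normal form.* Put $K=\varphi_X^z\varphi_N^{-z}$. Then $K|_{z=0}=\mathrm{id}$ and
$$\partial_zK=DK\cdot(\varphi_N^{-z})^*W=DK\cdot e^{-z\,\mathrm{ad}_N}W. \tag{9}$$
Let $W_\lambda$ be the component of $W$ of weight $\lambda$. Since $[M,W_\lambda]=0$, we have $\mathrm{ad}_N^jW_\lambda=0$ for $j>\lambda$. For $j\le\lambda$, the field $z^j\mathrm{ad}_N^jW_\lambda$ has level $\lambda-j\ge0$. So $e^{-z\,\mathrm{ad}_N}W$ has levels $\ge0$.

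Integration in $z$ raises the level by $1$. Induction on the power of $z$ in (9) therefore shows that $K-\mathrm{id}$ has levels $\ge1$. The same then holds for $\Theta K-\mathrm{id}$.

Let $\sigma$ be the linear map $x_i\mapsto z^{h_i}x_i$. Conjugation by $\sigma$ multiplies a term of weight $\mu$ by $z^\mu$. Hence
$$\sigma^{-1}\Theta K\sigma-\mathrm{id}\quad\text{contains only positive powers of }z. \tag{10}$$

*Step 2: an identity in $SL_2$.* Define the linear maps
$$a=\varphi_M^{-1/z},\qquad b=\sigma^{-1}\varphi_N^z\,a .$$
For $N=y\partial_x$ and $M=x\partial_y$ on $\mathbb C^2$, one computes $b(x,y)=(y,\,zy-x)$. This is an element of $SL_2(\mathbb C[z])$. In general, the triple integrates to a polynomial representation of $SL_2(\mathbb C)$ on $\mathbb C^n$, and $b$ is the image of this element. So $b$ and $b^{-1}$ are polynomial in $z$.

*Step 3: factorization.* Put
$$\mathrm{id}+g=a^{-1}\varphi_N^{-z}\varphi_V^z\,a,\qquad\mathrm{id}+u=a^{-1}\Theta a .$$
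Then $u=e^{-z^{-1}\mathrm{ad}_M}\theta$ contains only nonpositive powers of $z$, and its $z^0$ coefficient is $\theta$. Using $\varphi_V^z\Theta=\Theta\varphi_X^z=\Theta K\varphi_N^z$ and $\varphi_N^za=\sigma b$, we find
$$(\mathrm{id}+g)\circ(\mathrm{id}+u)=b^{-1}\big(\sigma^{-1}\Theta K\sigma\big)b .$$
By (10) and Step 2, the right side is $\mathrm{id}+v$, where $v$ contains only positive powers of $z$. So $(u,v)$ is the unique pair of Lemma 3, with $\Pi$ the projection onto nonpositive powers of $z$.

The map $g$ is built only from $V$, $N$ and $M$. It is holomorphic for $\frac12\le|z|\le2$ and $x$ in a fixed neighbourhood of $0$, and it is $O(|x|^2)$. Cauchy's estimates give $|g|_r=O(r^2)$, with the $\ell^1$ norm on Laurent coefficients. For small $r$ we thus have $|g|_{3r}\le r/2$. Lemma 3 with $\delta=r$ gives $|\theta|_r\le|u|_r<\infty$. $\square$

**Remark.** The divergent example of [SZ2] is $(y-x^2+x^3)\partial_x+(z+2x^4)\partial_y$. It is shown in [SV] that this field violates their condition. Its nonlinear terms have weights $2$, $4$ and $8$. So its distinguished transformation to the $\mathfrak{sl}_2$ normal form converges, by Proposition 8.

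## 7. Proofs of Theorem A and the Corollary

*Proof of Theorem A.* Pull $V$ back by the Taylor polynomial of degree $k$ of $\hat\Phi$. The nonlinear part of order $<k$ of the resulting field commutes with $M$, so this field is prepared.

Apply Proposition 7, which leaves that part unchanged, and then Proposition 8. The transformation of Proposition 8 lies in $\mathrm{id}+\mathfrak g_k$, because the field is already normalized in orders $<k$. The composition of the three maps is convergent, normalizing, and has the same $k$-jet as $\hat\Phi$.

In the real case, the coordinates (2) can be chosen real. In Proposition 5 we replace the coefficients of $U$ by their real parts, which preserves both the equation and the estimate. All the other operations preserve real series. $\square$

*Proof of the Corollary.* Put $\varepsilon_i=\xi_i^2$, and regard the family as one vector field on $\mathbb C^{n+m}$ with $\dot\xi=0$. Its linear part is $N$, and $N,M,H$ act trivially on $\xi$.

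Let $\mathcal A$ be the class of fields that have no $\partial_{\xi_i}$ components and are even in each $\xi_i$. For $R\in\mathcal A$, the operators $L$, $L^*$ and $J$ in Proposition 5 preserve $\mathcal A$. So that proof applies to $B,F\in\mathcal A$, with $Q$ the projection onto $\mathcal A\cap\mathfrak g_k$, and it gives $U\in\mathcal A$.

Composition and pullback by maps in $\mathrm{id}+\mathcal A$, monomial projections, diagonal rescalings and the recursion (1) all preserve $\mathcal A$. So the proof of Theorem A, with $k=1$, gives a convergent normalizing map in $\mathrm{id}+\mathcal A$. Such a map has the form $(x,\xi)\mapsto(\Phi_\varepsilon(x),\xi)$, with $\Phi_\varepsilon(x)$ holomorphic in $(x,\varepsilon)$. $\square$

## 8. Proof of Theorem B

Write $x=(x',x'')$, where the coordinates $x''$ span the summands with $\lambda=0$ in (2). Expand a function or vector field as $g=\sum g_{d,\beta}(x')\,x''^{\beta}$, with $g_{d,\beta}$ homogeneous of degree $d$. Put
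$$g^\sharp(t)=\sum_{d,\beta}\|g_{d,\beta}\|\,t^{d+|\beta|}.$$
Write $\ll$ for coefficientwise inequality. Then $(g_1g_2)^\sharp\ll g_1^\sharp g_2^\sharp$, and $g$ converges if and only if $g^\sharp$ does. The triple acts on each coefficient $g_{d,\beta}$ separately. We need two estimates on these coefficients.

**(a)** *If $F\in\operatorname{Im}\mathrm{ad}_M$, then $\|F\|$ and $\|\mathcal D_MF\|$ are at most $C\|[N,F]\|$, where $C$ depends only on the triple.*

Since $\mathrm{ad}_N^*=\mathrm{ad}_M$, the fields of each degree split orthogonally into irreducible modules with orthonormal bases as in (2). In each module, $\operatorname{Im}\mathrm{ad}_M$ is spanned by the $e_m$ with $m<\lambda$. For these $m$,
$$1\le(m+1)(\lambda-m),\qquad m(\lambda-m+1)\le2(m+1)(\lambda-m).$$
So $\|F\|\le\|[N,F]\|$ and $\|[M,F]\|\le\sqrt2\,\|[N,F]\|$. Now use $\mathcal D_MF=[M,F]+DM\cdot F$.

**(b)** *If $g(x')$ is homogeneous of degree $d$ and $Mg=0$, then $\|g\|\le\sqrt n\,\|gM\|$.*

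Let $I$ index the coordinates $e_m$ with $m<\lambda$ in (2). It is nonempty because $N\ne0$. By (2),
$$\|gM\|^2\ge\sum_{i\in I}\|x_ig\|^2=\sum_\alpha|g_\alpha|^2\|x^\alpha\|^2\sum_{i\in I}\frac{\alpha_i+1}{d+1}.$$
Every monomial of $g$ has $\alpha\cdot h\ge0$. We have $h_i\le n-1$ for $i\in I$, and $h_i\le-1$ for the other coordinates of $x'$. Hence $\sum_{i\in I}\alpha_i\ge d/n$, and the inner sum is at least $1/n$. This proves (b).

Now write $([N,U]+fM)^\sharp=t\,y(t)$, so that $y(0)=0$. Since $\operatorname{Im}\mathrm{ad}_N\perp\operatorname{Ker}\mathrm{ad}_M$, both $[N,U]^\sharp$ and $(fM)^\sharp$ are $\ll ty$. Put
$$t\,w(t)=(U^0)^\sharp+(\mathcal D_MU^0)^\sharp.$$
The series $w$ converges and $w(0)=0$. Applying (a) to $U-U^0$ and (b) to $f$ gives
$$U^\sharp\ll t(Cy+w),\qquad(\mathcal D_MU)^\sharp\ll t(Cy+w),\qquad f^\sharp\ll\sqrt n\,y .$$

Let $\mathcal R(t)=\sum_{i,\alpha}|R^i_\alpha|t^{|\alpha|}$, a convergent series which is $O(t^2)$. In (1) we have $DU\cdot W=f\,\mathcal D_MU$. Therefore
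$$y\ll\Omega(t,y):=t^{-1}\mathcal R\big(t(1+Cy+w)\big)+\sqrt n\,y\,(Cy+w).$$
The function $\Omega$ is analytic at $(0,0)$, has nonnegative coefficients, and satisfies $\Omega(0,0)=\partial_y\Omega(0,0)=0$. By the implicit function theorem, the equation $Y=\Omega(t,Y)$ has an analytic solution with $Y(0)=0$. Induction on the coefficients gives $y\ll Y$. So $U$ and $f$ converge. $\square$

## 9. Proof of Theorem C

The notions of normal form and distinguished transformation depend only on the triple, so we may use any linear coordinates. On $\mathbb C^4$, with coordinates $(x,y,z,\tau)$, take
$$N=y\partial_x+z\partial_y,\qquad M=2x\partial_y+2y\partial_z,\qquad Z=\tau^2\partial_\tau .$$
The map
$$\Xi(x,y,z,\tau)=(x+\tau y-\tau^2,\ y-\tau z,\ z,\ \tau)$$
is a polynomial automorphism tangent to the identity. Define the polynomial field $V$ by $\Xi^*V=N+Z$.

The divergent series
$$\phi(\tau)=\sum_{j\ge0}(-2)^j\,j!\,\tau^{2j+2}$$
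satisfies $\phi+\tau Z\phi=\tau^2$. Put $T=(x+\phi,\ y+Z\phi,\ z+Z^2\phi,\ \tau)$. Then
$$(\Xi\circ T)^*V=T^*(N+Z)=N+Z-(Z^3\phi)\,\partial_z ,$$
which is a normal form. Moreover,
$$\Xi\circ T-\mathrm{id}=\tau(y\partial_x-z\partial_y)+(Z\phi-\tau Z^2\phi)\,\partial_y+(Z^2\phi)\,\partial_z .$$
This field lies in $\operatorname{Im}\mathrm{ad}_M$, because $M\tau=0$ and
$$[M,z\partial_x]=2(y\partial_x-z\partial_y),\qquad[M,\partial_x]=-2\partial_y,\qquad[M,\partial_y]=-2\partial_z .$$
So $\Xi\circ T$ is the distinguished transformation. It and its normal form diverge, since $Z^2\phi$ and $Z^3\phi$ do.

For a regular example, replace the coordinate $\tau$ by a second block $(x',y',z')$, and add to $N$ and $M$ their copies in these variables. Put
$$\tau=2x'z'-y'^2,\qquad Z=\tfrac12\tau\,(x'\partial_{x'}+y'\partial_{y'}+z'\partial_{z'}).$$
Then $N\tau=M\tau=0$ and $Z\tau=\tau^2$, and $Z$ commutes with $N$ and $M$. Let $\Xi$ and $T$ fix the second block. The computation above then applies unchanged. $\square$
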